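\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cl}{\mathcal}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}

\title{Soliton Resolution for the Focusing Energy--Critical Wave Equation without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider arbitrary finite energy solutions of the focusing energy--critical wave equation on $\R\times\R^N$, $N\ge3$. We show that a solution stays bounded in the energy space unless its norm tends to infinity in finite time. In the bounded case, every sequence of times approaching the end of the lifespan has a subsequence along which the solution splits into a radiation term, finitely many decoupled traveling waves, and a remainder that vanishes in the energy space. No symmetry, smallness or nondegeneracy is assumed.
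\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of
\begin{equation}\label{nlw}
\Box u:=\p_t^2u-\Delta u=f(u):=|u|^{\frac4{N-2}}u,\qquad (t,x)\in\R\times\R^N,\quad N\ge3,
\end{equation}
with data in $\HH=\dot H^1\times L^2$. Each datum generates a unique maximal solution $\vec u=(u,u_t)\in C((T_-,T_+);\HH)$ that lies in $L^{2(N+1)/(N-2)}_{t,x}$ on compact time intervals. The energy
\[
E=\tfrac12\|\vec u\|_\HH^2-\int F(u)\,dx,\qquad F(u)=\tfrac{N-2}{2N}|u|^{\frac{2N}{N-2}},
\]
is conserved. The equation, $E$ and the norm of $\HH$ are invariant under the scaling $u\mapsto\lambda^{m}u(\lambda t,\lambda x)$, where $m=\frac{N-2}2$.

For $|\ell|<1$ let $\Sigma_\ell$ be the set of nonzero $Q\in\dot H^1$ with $-\Delta Q+(\ell\cdot\nabla)^2Q=f(Q)$. The traveling waves $Q(x-\ell t)$ are the Lorentz transforms of the stationary solutions. The soliton resolution conjecture asserts that they, together with a radiation term, describe every solution whose norm does not diverge in finite time.

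Most work on the conjecture starts from the type II hypothesis
\begin{equation}\label{bdd}
\sup_{0\le t<T_+}\|\vec u(t)\|_\HH<\infty .
\end{equation}
For radial solutions, resolution along one sequence of times was proved in \cite{DKM12} for $N=3$, in \cite{CKLS} for $N=4$, by Rodriguez \cite{Rod} for odd $N\ge5$, and in \cite{JK} for $N=6$. Radial resolution for all times is due to Duyckaerts, Kenig and Merle in odd dimensions \cite{DKM13,DKM23}, to \cite{DKMM,CDKM} for $N=4,6$, and to Jendrej and Lawrie \cite{JL} for all $N\ge4$. The three-dimensional paper \cite{DKM13} does not need \eqref{bdd}, while \cite{DKM23,JL} assume it.

Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained the resolution along one sequence of times for $3\le N\le5$, under \eqref{bdd}. Chen, Holmer and Shen recently showed that the profiles can depend on the sequence \cite{CHS1,CHS2}. They also proved the resolution along a subsequence of any given sequence for bounded global solutions in dimension three \cite[Theorem 2.4]{CHS3}.

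We treat all data, all sequences of times and all dimensions. Our first result disposes of the hypothesis \eqref{bdd}.

\begin{thm}[A priori bound]\label{thm0}
Let $N\ge3$. There is a nondecreasing function $\Phi$ such that every solution of \eqref{nlw} defined on $[0,2T]$ satisfies
\[
\sup_{0\le t\le T}\|\vec u(t)\|_\HH\le\Phi(\|\vec u(0)\|_\HH).
\]
Consequently, either \eqref{bdd} holds, or $T_+<\infty$ and $\|\vec u(t)\|_\HH\to\infty$ as $t\to T_+$.
\end{thm}

We call $\vec g_n\in\HH$ a \emph{multi-soliton sequence} if there are $J\ge0$, velocities $|\ell_j|<1$, profiles $Q_j\in\Sigma_{\ell_j}$, scales $\lambda_{j,n}>0$ and centers $x_{j,n}$ such that
\begin{gather*}
\vec g_n=\sum_{j=1}^J(Q_{j,n},-\ell_j\cdot\nabla Q_{j,n})+o_\HH(1),\qquad Q_{j,n}(x)=\lambda_{j,n}^{-m}Q_j\Big(\frac{x-x_{j,n}}{\lambda_{j,n}}\Big),\\
\frac{\lambda_{j,n}}{\lambda_{k,n}}+\frac{\lambda_{k,n}}{\lambda_{j,n}}+\frac{|x_{j,n}-x_{k,n}|}{\lambda_{j,n}}\to\infty\qquad(j\ne k).
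\end{gather*}

\begin{thm}[Blow--up solutions]\label{thm1}
Let $N\ge3$, and let $u$ solve \eqref{nlw} with $T_+<\infty$ and $\liminf_{t\to T_+}\|\vec u(t)\|_\HH<\infty$. There are $\vec v_0\in\HH$ and a finite set $\cl S\subset\R^N$ with the following property. Every sequence $t_n\to T_+$ has a subsequence along which $\vec u(t_n)-\vec v_0$ is a multi-soliton sequence, with $J\ge1$ and
\[
\lambda_{j,n}=o(T_+-t_n),\qquad x_{j,n}=a_j-(T_+-t_n)(\ell_j+o(1)),\quad a_j\in\cl S .
\]
\end{thm}

\begin{thm}[Global solutions]\label{thm2}
Let $N\ge3$, and let $u$ be any solution of \eqref{nlw} with $T_+=\infty$. There is a finite energy free wave $v$ with the following property. Every sequence $t_n\to\infty$ has a subsequence along which $\vec u(t_n)-\vec v(t_n)$ is a multi-soliton sequence, with $\lambda_{j,n}/t_n\to0$ and $x_{j,n}/t_n\to\ell_j$.
\end{thm}

Since the sequence is arbitrary, the solution minus its radiation approaches the set of decoupled sums of solitons continuously in time. Compared with the main theorems of \cite{Rod}, we drop radial symmetry, the restriction on $N$ and the special choice of times. We also drop \eqref{bdd} in the global case, and weaken it to a necessary condition in the blow--up case. For radial solutions, Theorem \ref{thm0} removes \eqref{bdd} in the same way from the finer statements of \cite{DKM23,JL}.

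Two questions remain open here. We do not describe the solutions whose norm diverges. We also do not prove that $J$ and the $\ell_j$ are independent of the subsequence. For global solutions in dimension three, \cite{CHS3} shows that the set of velocities is. The profiles $Q_j$ are not, by \cite{CHS1,CHS2}.

The paper is organized as follows. Section 2 collects preliminary facts. Section 3 proves Theorem \ref{thm0} by combining Levine's convexity argument \cite{Lev} with a new Morawetz identity outside a light cone. Different weighted estimates in that region appear in \cite{AS}. Section 4 studies the self-similar energy of \cite{AM}, which entered this problem in \cite{KM,DJKM}. We prove that a truncated version of it is monotone up to an error that does not grow with the number of scales. Section 5 uses this to show that the solution is asymptotically self-similar. Its use of the virial identity and of outgoing data is modeled on \cite{JK,DJKM}, and it recovers the radiation term of \cite{DKM19} in all dimensions. Section 6 applies the monotonicity formula in both time directions to exclude soliton collisions. Ruling out collisions is also the strategy of \cite{DKM23,JL}, and a two-ended estimate is central to \cite{CHS3}. Section 7 proves Theorems \ref{thm1} and \ref{thm2}.

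\section{Preliminaries}

We write $p=\frac{N+2}{N-2}$, $2^*=p+1$, $q=\frac{2(N+1)}{N-1}$, $r=|x|$, $\p=\nabla_{t,x}$, $\p_\ell=\p_t+\ell\cdot\nabla$, and
\[
\rho=|\p u|^2+|u|^{2^*}.
\]
The angular part of $\nabla$ is $\nabla'$, and $B_R$ is the ball of radius $R$ about $0$. The linear propagator is $S(t)$, and $S(\Omega)=L^{2(N+1)/(N-2)}(\Omega)$. Cutoffs are smooth and take values in $[0,1]$.

\subsection{Cauchy problem}
Let $\mathsf N=L^{q'}_t\dot W^{1/2,q'}_x$ and $\mathsf X=L^a_t\dot W^{1/2,b}_x$, where $a=pq'$ and $\frac1a+\frac Nb=\frac{N-1}2$. Since $a>q$, the pair $(a,b)$ is strictly admissible. Strichartz estimates bound a linear wave in $S\cap\mathsf X\cap L^\infty\HH$ by its data and by its source in $L^1L^2+\mathsf N$. The fractional chain rule, Sobolev's inequality and H\"older's inequality give
\begin{equation}\label{nl}
\|f(u)\|_{\mathsf N}\lesssim\|u\|_{\mathsf X}^p,\qquad \|f(u)-f(v)\|_{L^{q'}}\lesssim\|(u,v)\|_S^{p-1}\|u-v\|_{L^q}.
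\end{equation}
We use the following standard facts \cite{KM,BCLPZ}, reviewed in \cite[Section 2.1]{Rod}.

(P1) Let $\|\vec u(0)\|_\HH\le M$, and let $\eps=\|S(t)\vec u(0)\|_{S(I)}$ be small in terms of $M$. Then $u$ exists on $I$ and differs from $S(t)\vec u(0)$ by $O(\eps^c)$ in $S(I)\cap L^\infty\HH$. Small data give global solutions, which depend continuously on the data and differ from the linear flow by $O(\|\vec u(0)\|_\HH^p)$.

(P2) Finite speed of propagation holds. In particular there is $\eps_0>0$ with the following property. If $\int_{|x-x_0|<4R}\rho(t_0)\le\eps_0$, then on $\{|t-t_0|\le2R,\ |x-x_0|\le R\}$ the solution agrees with a global solution of norm $\lesssim\|(\p u,u/R)(t_0)\|_{L^2(|x-x_0|<4R)}$. One can choose $t_0$ by averaging. So smallness of $\iint\rho$ gives smallness in $S$, and in energy at every time, on a smaller region.

(P3) \emph{Truncation.} Let $\chi=1$ on $B_{1/2}$ be a cutoff supported in $B_1$, and let $\int_{R/4<r<R}\rho(0)$ be small. The solution with data $\chi(x/R)\vec u(0)$ equals $u$ for $r<R/2-|t|$, and equals a small solution for $r>R/3+|t|$. So it exists for $|t|\le R/20$ if $u$ does, with a comparable bound.

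\subsection{Conservation laws and self-similar variables}
Let
\[
\cl L=\tfrac12(|\nabla u|^2-u_t^2)-F(u),\qquad e_\ell=u_t\p_\ell u+\cl L,\qquad D=tu_t+x\cdot\nabla u+mu,
\]
and define the currents $\mathbf P_\ell=(e_\ell,\ \ell\cl L-\p_\ell u\nabla u)$ and $\mathbf J=(u_tD+t\cl L,\ x\cl L-D\nabla u)$. With the space-time divergence,
\begin{equation}\label{laws}
\dv\mathbf P_\ell=0,\qquad \dv\mathbf J=\cl L,\qquad \tfrac12\Box u^2=u_t^2-|\nabla u|^2+|u|^{2^*}.
\end{equation}
These identities hold against Lipschitz test functions. Indeed, after mollifying in $x$ at scale $\eps$, the error in the equation is $o(\eps^{1/2})$ in $L^{q'}$, while the mollified $\p u$ is $O(\eps^{-1/2})$ in $L^q$. If $\omega$ is homogeneous of degree $-1$ in $(t,x)$, then
\begin{equation}\label{omJ}
\dv(\omega\mathbf J)=D(\omega_tu_t-\nabla\omega\cdot\nabla u).
\end{equation}

For $t>0$ write $u=t^{-m}w(s,y)$, with $s=\log t$ and $y=x/t$, so that $D=t^{-m}w_s$. The equation becomes $\cl Pw=f(w)$. The operator $\cl P$ has coefficients independent of $s$, and its principal part is $\p_s^2-2y\cdot\nabla\p_s-\Delta+y_iy_j\p_i\p_j$. For a weight $g(y)$ put $A_g=g+y\cdot\nabla g$ and
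\begin{align}
\M_g(s)&=\int g\Big[\tfrac12w_s^2+\tfrac12|\nabla w|^2-\tfrac12(y\cdot\nabla w)^2+\tfrac{m(m+1)}2w^2-F(w)\Big]dy\label{M1}\\
&=\int g(x/t)\,(\cl L+u_tD/t)\,dx-\frac m2\int A_gw^2\,dy.\label{M2}
\end{align}
Taking $\omega=g(x/t)/t$ in \eqref{omJ} gives
\begin{equation}\label{Mg}
\M_g'=-\int\big[A_gw_s^2+w_s(\nabla g-A_gy)\cdot\nabla w\big]dy .
\end{equation}
Let $g_0=(1-|y|^2)^{-1/2}$. For $g=\chi g_0$, \eqref{Mg} reads
\begin{equation}\label{Mchi}
\M_{\chi g_0}'=-\int\big[\chi g_0^3w_s^2+w_s\cl Bw\big]dy,\qquad \cl B=g_0\big[(y\cdot\nabla\chi)(\p_s-y\cdot\nabla)+\nabla\chi\cdot\nabla\big].
\end{equation}
For $w\in H^1_0(B_1)$ and $O\subset B_1$, the inequalities of H\"older and Hardy give
\begin{equation}\label{hardy}
\int_Og_0|w|^{2^*}\lesssim\|\nabla w\|_2^{1/2}\|w\|_{L^{2(N+1)/(N-2)}(O)}^{2^*-1/2}.
\end{equation}

\subsection{Linear behavior}

\begin{lem}\label{disp}
Let $V$ be a free wave, and let $\cl K=\|V(1)\|_2+\sum_\Gamma\|\Gamma V(1)\|_2$. Here $\Gamma$ runs over $t\p_t+x\cdot\nabla$, the boosts and the rotations. There is $c>0$ such that for $T\ge1$,
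\begin{gather*}
\|V(T)\|_2+\|(T-r)\p V(T)\|_2+T\|\nabla'V(T)\|_2\lesssim\cl K,\\
\|V\|_{(S\cap\mathsf X)([T,\infty))}\lesssim(\|\vec V\|_\HH+\cl K)^{1-c}(\cl K/T)^c .
\end{gather*}
\end{lem}

\begin{proof}
The first bound is the conformal energy estimate \cite[Section 6.3]{Hor}. On $t/2<r<2t$ apply $\|g\|_{2^*}\lesssim\prod_i\|\p_ig\|_2^{1/N}$ in polar charts, and elsewhere apply Sobolev's inequality. This gives $\|V(t)\|_{2^*}\lesssim(\|\vec V\|_\HH+\cl K)^{1/N}(\cl K/t)^{1-1/N}$. Since $S$ and $\mathsf X$ are strictly admissible, we may interpolate with a nearby Strichartz norm.
\end{proof}

On $\R_s\times\R^N_y$ let $\Y=H^{1/2}(\R^{1+N})\cap\ell^2L^q$ and $\Y^*=H^{-1/2}(\R^{1+N})+\ell^2L^{q'}$. The $\ell^2$ sum is over unit intervals in $s$.

\begin{lem}\label{ret}
If $G$ is supported in $\{s\ge s_0,\ |y|\le4\}$, the retarded solution of $\cl P\phi=G$ satisfies $\|\phi\|_\Y\lesssim\|G\|_{\Y^*}$.
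\end{lem}

\begin{proof}
First let $G$ be supported in $|s|\le1$, and return to the variables $(t,x)$. The part of the $H^{-1/2}$ source with frequencies $|\tau|\gg\langle\xi\rangle$ is inverted elliptically, with a solution in $H^{3/2}$. The Strichartz estimates at the level $\dot H^{1/2}$ apply to the rest. They bound $\phi$ locally in $H^{1/2}\cap L^q$, and for $s\ge2$ they give a free wave with data in $\dot H^{1/2}\times\dot H^{-1/2}$. By scaling, the $\Y$ norm of $\phi$ on $[k,k+1]$ is $\lesssim e^{-k/2}\|G\|_{\Y^*}$. Translation in $s$ and Young's inequality give the general case.
\end{proof}

For a free wave with data $(V_0,V_1)$, and for $\tau,z\in\R$ and $\theta\in S^{N-1}$, set
\[
g_V(\tau,\theta)=\int e^{-i\tau x\cdot\theta}(V_1-\theta\cdot\nabla V_0)\,dx,\qquad
\cl R_\pm V(z,\theta)=c_N\int e^{iz\tau}(\mp i\tau)^{\frac{N-1}2}g_V\,d\tau .
\]
These are the radiation fields; see \cite{DKM19,CL}. Both $\cl R_\pm$ are isometries from $\HH$ onto $L^2(\R\times S^{N-1})$, and
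\begin{equation}\label{rad}
\lim_{t\to\pm\infty}\int_{r>|t|-A}|\p V|^2dx=\|\cl R_\pm V\|_{L^2(\pm z>-A)}^2 .
\end{equation}
Up to sign, $\cl R_-$ equals $\cl R_+$ for odd $N$, and equals the Hilbert transform of $\cl R_+$ in $z$ for even $N$. Let $\mathsf A$ be the self-adjoint generator of the scaling on $\HH$. The Hilbert transform compressed to a half-line is the Mellin multiplier $\pm i\tanh(\pi\zeta)$. Hence, for even $N$ (compare \cite{CKS}),
\begin{equation}\label{mellin}
\|\tanh(\pi\mathsf A)V\|_\HH\lesssim\|\cl R_+V\|_{L^2(z>0)}+\|\cl R_-V\|_{L^2(z<0)}.
\end{equation}

\begin{lem}\label{psdo}
Let $Z_n\rightharpoonup0$ in $\HH$ be supported in $r\le C_0$, and let $\vartheta(z)$ be smooth and bounded. There are $Y_n\in\HH$ with $\|Y_n\|_{\HH(r>C_0+1)}\to0$ and $\cl R_\pm Y_n-\vartheta\cl R_\pm Z_n\to0$ in $L^2$ for both signs.
\end{lem}

\begin{proof}
Define $g_{Y_n}$ by inserting $\vartheta(x\cdot\theta)\varrho(\tau)$ into the integral defining $g_{Z_n}$. Here $\varrho$ is an even cutoff, zero near $0$ and one for $|\tau|\ge1$. The pair $(\nabla Y_{0,n},Y_{1,n})$ is obtained from $(\nabla Z_{0,n},Z_{1,n})$ by a fixed pseudodifferential operator of order $0$. Its kernel is smooth and rapidly decreasing off the diagonal, which gives the first claim.

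If $\vartheta\in C_c^\infty$, then $g_{Y_n}=\varrho\,(\hat\vartheta*_\tau g_{Z_n})$. Now $g_{Z_n}\to0$ locally uniformly, and the ratio of the values of $(\mp i\tau)^{(N-1)/2}$ at $\tau$ and $\tau-\tau'$ tends to $1$ as $|\tau|\to\infty$. This gives the second claim. Taking $\vartheta=1$ on $[-C_0,C_0]$ shows that $\cl R_\pm Z_n\to0$ outside a bounded interval, and the general case follows.
\end{proof}

\subsection{Self-similar solutions}
The next lemma is a variant of a result in \cite{KM}.

\begin{lem}\label{noss}
If $w\in H^1(\R^N)$ is supported in $\overline{B_1}$ and $t^{-m}w(x/t)$ solves \eqref{nlw} in distributions, then $w=0$.
\end{lem}

\begin{proof}
Passing to the Poincar\'e ball, the function $U(x)=\big(\frac2{1+r^2}\big)^mw\big(\frac{2x}{1+r^2}\big)$ solves $-\Delta U=f(U)$ in $B_1$. So it is $C^2$ there. With $d=1-r$ we have $1-|y|\simeq d^2$. Thus $w\in H^1_0$ and Hardy's inequality give $U_r,\,U/d\in L^2$.

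Pohozaev's identity says that $U_r^2-|\nabla'U|^2+2F(U)+\frac{2m}rUU_r$ has mean zero on every sphere. Let $\varphi$ be a radial cutoff, compactly supported in $B_1$, with $|\varphi'|\lesssim1/d$. Then $\int\varphi^2(|\nabla U|^2-2F(U))=O(1)$. Testing the equation with $\varphi^2U$ gives $\int\varphi^2(|\nabla U|^2-2^*F(U))=O(1)$. Subtracting and letting $\varphi\uparrow1$, we get $U\in H^1_0(B_1)$. Pohozaev's nonexistence theorem \cite[Theorem III.1.3]{Str} now gives $U=0$.
\end{proof}

\section{Boundedness in the energy space}

In this section we prove Theorem \ref{thm0}. Let $H(t)=\int\rho(t,x)\,dx$. We first bound time averages of $H$, and then show that they control $H$ pointwise.

\begin{lem}\label{levine}
If $u$ is a solution on $[0,T]$, then $\int_0^T(1-t/T)^NH(t)\,dt\lesssim TH(0)$.
\end{lem}

\begin{proof}
Let $g=u-u(0)\in C^1([0,T];L^2)$. By conservation of energy,
\[
\frac d{dt}\int gu_t=\tfrac{2(N-1)}{N-2}\|u_t\|_2^2+\tfrac2{N-2}\|\nabla u\|_2^2-2^*E+\int\big(\nabla u\cdot\nabla u(0)-f(u)u(0)\big).
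\]
We have $\frac{2(N-1)}{N-2}>\frac{2N}{N-1}$ and $H(t)\lesssim\|\vec u(t)\|_\HH^2+H(0)$. So the right side is at least $\frac{2N}{N-1}\|u_t\|_2^2+cH(t)-CH(0)$. Multiply by $(T-t)^N$ and integrate. The left side becomes
\[
I=N\int_0^T(T-t)^{N-1}\!\int gu_t\,dx\,dt=\tfrac{N(N-1)}2\int_0^T(T-t)^{N-2}\|g\|_2^2\,dt .
\]
Cauchy--Schwarz gives $I\le\frac{2N}{N-1}\int_0^T(T-t)^N\|u_t\|_2^2\,dt$, and the lemma follows.
\end{proof}

\subsection{An exterior Morawetz identity}
Let $\sigma=r^2-t^2$ and $\Omega=\{\sigma>0\}$.

\begin{lem}\label{mor}
There is a density $\cl Q\ge0$ on $\Omega$ such that $\cl Q\,dx\,dt$ is scale invariant, $\cl Q\gtrsim|\p(\sigma^{m/2}u)|^2$ on each compact subset of $\Omega$, and
\[
\iint_{\Omega\cap\{|t|<T\}}\cl Q\lesssim\frac1T\int_{-2T}^{2T}H(t)\,dt .
\]
\end{lem}

\begin{proof}
Let $z=t/r$, $\omega=\sigma_+^{(N-1)/2}r^{-N}$ and $\Psi=\int_0^{z}(1-\zeta^2)_+^{(N-1)/2}d\zeta$. These weights are locally Lipschitz away from the origin, with $\Psi_t=\omega$ and $\Psi_r=-z\omega$. Put
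\[
\mu=mu/\sigma,\qquad a=u_t-\mu t,\qquad b=u_r+\mu r .
\]
Thus $(a,b)=\sigma^{-m/2}\p_{t,r}(\sigma^{m/2}u)$ and $D=ta+rb$. Also $\omega_tu_t-\omega_ru_r=\omega Y$, where $Y=-\frac{N-1}\sigma D+\frac Nrb-\mu$. By \eqref{laws} and \eqref{omJ},
\begin{align*}
\dv\big(N\Psi\mathbf P_0+m\omega u\,(u_t,-\nabla u)\big)&=\omega\big[(N-1)u_t^2+Nzu_tu_r+|\nabla u|^2+muY\big]\\
&=\omega\big[(N-1)a^2+Nzab+b^2+|\nabla'u|^2-\mu D\big],\\
\dv(\omega\mathbf J)&=\omega DY,\\
\dv\big(\tfrac12\omega\mu u\,(t,x)\big)&=\omega\mu D .
\end{align*}
Let $\mathbf K$ be the combination of these three currents with coefficients $1$, $-\frac{N-2}N$, $\frac2N$. The terms $\mu D$ cancel. With $\alpha=a\sqrt{1-z^2}$, $\beta=za+b$ and $\gamma=z\beta/\sqrt{1-z^2}$, we find
\[
\dv\mathbf K=\cl Q:=\omega\Big[(N-1)\alpha^2+2(N-2)\alpha\gamma+\tfrac{(N-1)(N-2)}N\gamma^2+\tfrac2N\beta^2+|\nabla'u|^2\Big].
\]
The form in $(\alpha,\gamma)$ has determinant $\frac{N-2}N>0$, which gives the lower bound. Finally $|\mathbf K|\lesssim\rho+u^2/r^2$. Integrate against a cutoff in $t$ and use Hardy's inequality. Removing a ball of radius $\eps$ about the origin costs $o(1)$, because $\vec u$ is continuous in $\HH$.
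\end{proof}

Let $\varphi$ be a cutoff supported in $\Omega$. Testing the last identity in \eqref{laws} with $\varphi^N$ gives
\begin{equation}\label{loc1}
\iint\varphi^N\rho\lesssim_\varphi\iint_{\supp\varphi}\cl Q+\iint\varphi^{N-2}u^2 .
\end{equation}
By H\"older's inequality the last term is $\lesssim(\iint\varphi^N\rho)^{2/2^*}$. Hence
\begin{equation}\label{loc2}
\iint\varphi^N\rho\lesssim_\varphi1+\iint_{\supp\varphi}\cl Q .
\end{equation}

\begin{lem}\label{gap}
Let $\cl A=\{\frac14<r<4,\ |t|<r\}$ and let $K\subset\cl A$ be compact. If $\iint_{\cl A}\rho\le A$, then $\iint_K\rho\le C(A,K)\iint_{\cl A}\cl Q$.
\end{lem}

\begin{proof}
By \eqref{loc1} it suffices to bound $\iint_{K'}u^2$, where $K\Subset K'\Subset\cl A$ is a smooth connected domain. Suppose that $\kappa_n^2=\iint_{K'}u_n^2\gg\iint_{\cl A}\cl Q_n$ along a sequence of solutions. By Poincar\'e's inequality, a subsequence of $u_n/\kappa_n$ converges in $H^1_{loc}(\cl A)$ to $c\,\sigma^{-m/2}$ with $c\ne0$.

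If $\kappa_n\not\to0$, Fatou's lemma gives $\sigma^{-N/2}\in L^1(\cl A)$, which is false. If $\kappa_n\to0$, then \eqref{loc1} gives $f(u_n)=O(\kappa_n^{2p/(p+1)})=o(\kappa_n)$ in $L^1_{loc}$. Hence $\Box\sigma^{-m/2}=0$. But $\Box\sigma^{-m/2}=m(m+1)\sigma^{-m/2-1}$.
\end{proof}

\subsection{Pointwise bounds}

\begin{proof}[Proof of Theorem \ref{thm0}]
For $0<t\le T$, Lemma \ref{levine} on $[0,2t]$ bounds the mean of $H$ over $[t/2,3t/2]$ by $CH(0)$. After scaling and translating, it suffices to show that $\int_{-20}^{20}H\le A$ implies $H(0)\le C(A)$. Let $\nu=|u(0)|^{2^*}dx$. Since $2E\le A$, we need only bound $\nu(\R^N)$.

\emph{Step 1.} Fix $x_0$ and let $u_k=2^{-km}u(2^{-k}t,x_0+2^{-k}x)$ for $k\ge0$. The set $\cl A$ is relatively compact in the translate of $\Omega$ by $(0,10e_1)$. Lemma \ref{mor} and \eqref{loc2}, with that vertex, give $\iint_{\cl A}\rho[u_k]\lesssim1+A$. Lemmas \ref{gap} and \ref{mor} then give $\sum_k\iint_K\rho[u_k]\le C(A,K)$. By (P2),
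\begin{equation}\label{annuli}
\sum_{k\ge0}\min\big(1,\ \nu\{2^{-k-1}<|x-x_0|\le2^{-k}\}\big)\le C(A)\qquad\text{for every }x_0 .
\end{equation}

\emph{Step 2.} Let $G_0$ be a ball of diameter $s_0=1$ with $\nu(G_0)>0$. Suppose that $G_j$ has diameter at most $s_j$. Let $s_{j+1}<s_j$ be the largest power of $2$ such that no closed ball of that radius carries more than half of $\nu|_{G_j}$. It exists because $\nu$ is absolutely continuous. Some ball of radius $2s_{j+1}$ carries more than half. So there is $G_{j+1}\subset G_j$ of diameter at most $s_{j+1}$ with $\nu(G_{j+1})\ge c\,\nu(G_j)$, where $c=c(N)$.

If $x_0\in G_J$, the $J$ disjoint annuli $\{s_{j+1}<|x-x_0|\le s_j\}$, $j<J$, each have mass at least $c^J\nu(G_0)/2$. Taking $J>C(A)$ in \eqref{annuli} shows that $\nu(G_0)\le2c^{-J}$.

\emph{Step 3.} By (P2), $\min(1,\nu(G_0))\lesssim\iint_{[-1,1]\times G_0^*}\rho$, where $G_0^*$ is a fixed dilate of $G_0$. By Step 2, $\nu(G_0)\le C'(A)\iint_{[-1,1]\times G_0^*}\rho$. Summing over a cover of $\R^N$ with bounded overlap proves the estimate.

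The estimate gives \eqref{bdd} when $T_+=\infty$. If $T_+<\infty$ and $\vec u(t_n)$ is bounded for some $t_n\to T_+$, apply it on $[0,t_n]$ from both endpoints.
\end{proof}

\section{Monotonicity up to an exterior error}

The flux $\int w_s\cl Bw$ in \eqref{Mchi} has no sign, and it need not be integrable in $s$ a priori. We control it by comparison with a solution supported inside the light cone.

Fix a cutoff $\chi$ supported in a ball $K\Subset B_1$, a closed ball $\cl C$ in the interior of $\{\chi=1\}$, and $\sigma\in(0,1)$. Put $\M=\M_{\chi g_0}$ and $\cl O=B_4\setminus\cl C$. For $I=[s_1,s_2]$, let $I^e$ be the set of points of $I$ within $\sigma$ of an endpoint, and let
\[
\cl Z=(I^e\times\cl O)\cup(I\times\{2<|y|<4\}),\qquad \NN(w)^2=\|(w,w_s)\|_{L^2(\cl Z)}\|w\|_{H^1(\cl Z)} .
\]

\begin{ppn}\label{mono}
There are $\eps_1,C>0$, depending on $K,\chi,\cl C,\sigma$ but not on $I$, such that the following holds. Let $w$ be a solution on $I$ and let $\eps\le\eps_1$. Assume that
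\begin{equation}\label{hyp}
\|w\|_{S(I'\times\cl O)}\le\eps\ \text{ for }I'\subset I,\ |I'|\le1,\qquad \sup_{s\in I}\|(w,\nabla w,w_s)\|_{L^2(\cl O\cap K)}\le\eps .
\end{equation}
\begin{enumerate}
\item[(a)] With $b^2=\int_I\int\chi w_s^2$, we have $\M(s_2)-\M(s_1)+\frac12b^2\le C\NN(w)^2$.
\item[(b)] Suppose also that $\cl P\bar w=0$ and that, for some $\alpha>0$ and $\kappa\in[\eps^{p-1},1]$,
\begin{gather*}
\|w\|_{H^1(\cl Z)}+\|\bar w\|_{H^1(\cl Z\cup(I\times K))}\le\alpha,\\
\|(w-\bar w,w_s-\bar w_s)\|_{L^2(\cl Z)}+\|\bar w\|_{H^1(I^e\times K)}+\|\bar w_s\|_{L^2(I\times K)}\le\kappa^2\alpha .
\end{gather*}
Then $\M(s_2)-\M(s_1)\le\|(\cl B-\cl B^*)\bar w\|_{L^2(I\times K)}^2+C\kappa\alpha^2$.
\end{enumerate}
\end{ppn}

Part (b) is needed only in even dimensions.

\begin{proof}
If $|I|\le2\sigma$, both claims follow at once from \eqref{Mchi}. Assume $|I|>2\sigma$ and write $\NN=\NN(w)$. Fix $h_0\ll\sigma$. Let $\delta_h\phi=\phi-\phi(\cdot-h,\cdot)$, and for a norm $E$ put
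\[
[\phi]_E^2=\int_0^{h_0}\|\delta_h\phi\|_E^2\frac{dh}{h^2},\qquad \tn\phi_E=\|\phi\|_E+[\phi]_E .
\]
If $(\zeta,\xi)$ is dual to $(s,y)$, then
\begin{equation}\label{planch}
[\phi]_{H^{1/2}}^2\simeq\iint\zeta^2\langle\zeta\rangle^{-1}\langle(\zeta,\xi)\rangle|\hat\phi|^2 .
\end{equation}

\emph{Step 1: removing the core.} Take a closed ball $\cl C'$, slightly larger than $\cl C$, in the interior of $\{\chi=1\}$. Choose three cutoffs.
\begin{itemize}
\item $\psi_0(y)$ is supported in $\cl O$ and equals $1$ on $B_3\setminus\cl C'$.
\item $\chi_1(y)$ equals $1$ near $\cl C'$ and is supported in the interior of $\{\chi=1\}$.
\item $\theta(s)$ equals $0$ within $\sigma/4$ of the ends of $I$ and outside $I$, and equals $1$ at distance at least $\sigma/2$ from the ends.
\end{itemize}
Let $\psi=\theta\psi_0$ and $w^o=\psi w$. Then
\[
\cl Pw^o=f(w^o)+G,\qquad G=[\cl P,\psi]w+(\psi-\psi^p)f(w).
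\]
Put $G_1=\chi_1G$ and $G_2=G-G_1$. The source $G_2$ is supported in $\cl Z$. We claim that
\begin{equation}\label{src}
\tn{G_2}_{\Y^*}\lesssim\NN,\qquad [w^o]_\Y\lesssim b+\NN .
\end{equation}

Let $\varphi,\tilde\varphi$ be cutoffs in $I\times\cl O$, with $\tilde\varphi=1$ on an $h_0$-neighborhood of $\supp\varphi$. Apply Lemma \ref{ret} to $\varphi w$ and to $\varphi\delta_hw$, and absorb the nonlinear terms using \eqref{nl} and \eqref{hyp}. We get
\[
\|\varphi w\|_\Y\lesssim\|\tilde\varphi w\|_{H^{1/2}},\qquad \|\varphi\delta_hw\|_\Y\lesssim\|\delta_h(\tilde\varphi w)\|_{H^{1/2}} .
\]
If $\tilde\varphi$ is supported in $\cl Z$, then $\tn{\tilde\varphi w}_{H^{1/2}}\lesssim\NN$ by \eqref{planch} and Cauchy--Schwarz. This proves the first bound in \eqref{src}. It also shows that the nonlinear part of $G_2$ is $O(\eps^{p-1}\NN)$ in the same norm.

Now let $\tilde\varphi$ be supported in $I\times(\{\chi=1\}\setminus\cl C)$ and independent of $s$ outside $I^e$. There the spatial part of $\cl P$ is elliptic. Both $\phi=w$ and $\phi=\delta_hw$ solve $\cl P\phi=V\phi$ with $V$ small in $L^\infty_sL^{N/2}_y$. Multiplying by $\phi$ times a squared cutoff bounds $\|\nabla\phi\|_{L^2}$ by $\|(\phi,\phi_s)\|_{L^2}$ on a slightly larger set. We use this for $\delta_hw$ on all of $I$, and for $w$ on $I^e$. By \eqref{planch},
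\[
[\tilde\varphi w]_{H^{1/2}}\lesssim\|\p_s(\tilde\varphi w)\|_2+\sup_{h<h_0}\|\nabla\delta_h(\tilde\varphi w)\|_2\lesssim b+\NN .
\]
Hence $[G]_{\Y^*}\lesssim b+\NN$. Lemma \ref{ret}, applied to $\delta_hw^o$, gives the second bound in \eqref{src}.

\emph{Step 2: the comparison solution.} Let $\tilde w$ solve $\cl P\tilde w=f(\tilde w)+G_1$ with $\tilde w=0$ for $s\le s_1$. In the variables $(t,x)$ it is supported in $r\le t-ce^{s_1}$. By \eqref{hyp} and (P2), $G_1$ has norm $O(\eps)$ in $L^1L^2+\mathsf N$ on each block $k\le s\le k+1$. Let $X_k$ be the $S\cap\mathsf X$ norm of the solution on that block. The source on block $j$ is supported in $r\le e^{j+1}$. So Lemma \ref{disp} and \eqref{nl} give
\[
X_k\lesssim\sum_{j\le k}e^{-c(k-j)}\big(\eps\,\mathbf 1_{j\le s_2}+X_j^p\big).
\]
The local theory applies to the forced equation. By a continuity argument, $\tilde w$ is global, $X_k\lesssim\eps$, and $X_k$ decays exponentially as $k\to\infty$. Thus the energy norm stays bounded. By Lemma \ref{disp}, the energy norm in $K$ also decays exponentially.

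Write $\Xi(\phi,\phi')=\iint\phi_s\cl B\phi'\,dy\,ds$. Apply \eqref{Mchi} to $\tilde w$ with $1-\chi$ in place of $\chi$. This is allowed because $G_1=0$ on $\supp(1-\chi)$ and $\tilde w$ vanishes near $|y|=1$. By \eqref{M1} and \eqref{hardy}, the functional has nonnegative lower limit along some sequence $s\to\infty$. Therefore
\begin{equation}\label{sign}
\Xi(\tilde w,\tilde w)\ge\tilde b^2:=\iint(1-\chi)\tilde w_s^2 .
\end{equation}

\emph{Step 3: proof of (a).} The difference $v=w^o-\tilde w$ solves $\cl Pv=f(w^o)-f(\tilde w)+G_2$. Lemma \ref{ret} and \eqref{nl} give $\|v\|_\Y\lesssim\NN$. Estimating $\delta_hf(w^o)$ and $\delta_hf(\tilde w)$ separately, they also give
\[
\|\delta_hv\|_\Y\lesssim\|\delta_hG_2\|_{\Y^*}+\eps^{p-1}\big(\|\delta_hw^o\|_\Y+\|\delta_hv\|_\Y\big).
\]
By \eqref{src},
\[
\tn v_\Y\lesssim\NN+\eps^{p-1}b,\qquad [\tilde w]_\Y\lesssim b+\NN .
\]
The operator $\cl B$ maps $H^{1/2}$ to $H^{-1/2}$ and commutes with Fourier multipliers in $s$. So \eqref{planch} gives
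\begin{equation}\label{bil}
|\Xi(\phi,\phi')|+|\Xi(\phi',\phi)|\lesssim[\phi]_{H^{1/2}}\tn{\phi'}_{H^{1/2}} .
\end{equation}
Next, $\int_I\int w_s\cl Bw$ differs from $\Xi(w^o,w^o)$ by an integral over $I^e$, which is $O(\NN^2)$. By \eqref{Mchi} and \eqref{sign},
\begin{equation}\label{master}
\M(s_2)-\M(s_1)+b^2+\tilde b^2\le-\Xi(\tilde w,v)-\Xi(v,\tilde w)-\Xi(v,v)+O(\NN^2).
\end{equation}
The right side is $\lesssim(b+\NN)(\NN+\eps^{p-1}b)$ by \eqref{bil}. This proves (a).

\emph{Step 4: proof of (b).} Now $\NN\le\alpha$ and $\NN(w-\bar w)\lesssim\kappa\alpha$, and the last term in \eqref{master} is $O(\kappa^2\alpha^2)$. Let $\bar v=\theta\,(\chi_1+(1-\chi_1)\psi_0)\,\bar w$ and $v'=v-\bar v$. Then
\[
\cl Pv'=f(w^o)-f(\tilde w)+(1-\chi_1)\big((\psi-\psi^p)f(w)+[\cl P,\psi](w-\bar w)\big)-\chi_1[\cl P,\theta]\bar w .
\]
The estimates above give $\tn{v'}_\Y\lesssim\kappa\alpha+\eps^{p-1}b=:\beta$. Also $\Xi(\bar v,\bar v)=O(\kappa^2\alpha^2)$. Integrating by parts in $s$, we find that the right side of \eqref{master} is
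\[
-\iint\tilde w_s\,(\cl B-\cl B^*)\bar v+O\big((b+\alpha)\beta\big).
\]
On $I\times\supp\nabla\chi$ write $\tilde w_s=(1-\chi)\tilde w_s+\chi(w^o_s-\bar v_s-v'_s)$. By \eqref{planch}, its $L^2$ norm is at most $\tilde b+b+C\beta$. Moreover $(\cl B-\cl B^*)\bar v=\theta(\cl B-\cl B^*)\bar w+O_{L^2}(\kappa^2\alpha)$. Young's inequality gives (b).
\end{proof}

\section{Self-similar regions}

Let $u$ be as in Theorem \ref{thm1} or \ref{thm2}. By Theorem \ref{thm0} it satisfies \eqref{bdd}. In the global case put $s_*=+\infty$.

In the blow--up case there are $\vec v_0\in\HH$ and a finite set $\cl S$ with the following property \cite[Section 3]{DKM11}. Near $T_+$, outside the backward light cones with vertices in $\{T_+\}\times\cl S$, $u$ agrees with the solution $v$ whose data at $T_+$ are $\vec v_0$. As noted in \cite{Rod}, the proof uses only the small data theory, so it is valid for all $N$. Replacing $u$ by $v$ in the other cones, we may treat one point at a time. We move it to the origin and reverse time. Then $u$ is defined for small $t>0$, and we put $s_*=-\infty$.

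In both cases (P2) gives, for every $\eps>0$,
\begin{equation}\label{ext}
\lim_{s\to s_*}\|(w,\nabla w,w_s)\|_{L^2(1+\eps<|y|<1/\eps)}=0,\qquad w\in H^1(\{s\text{ near }s_*\}\times\{2<|y|<4\}).
\end{equation}
For the second claim, each unit block in $s$ is controlled by the data, or by $\vec v_0$, on an annulus $r\simeq e^s$. Integrating over a neighborhood of $s_*$, define
\[
\cl D(s)=\int e^{-|s-s'|}\|w_s(s')\|_{L^2(B_4)}^2\,ds' .
\]
We call times $t_n=e^{s_n}$ \emph{quiet} if $s_n\to s_*$ and $\cl D(s_n)\to0$. We shall prove that all sequences with $s_n\to s_*$ are quiet.

\begin{lem}\label{exist}
For each $\eta>0$ there is $\Lambda$ such that every interval of length $\Lambda$ near $s_*$ contains a point where $\cl D<\eta$.
\end{lem}

\begin{proof}
For $k>1$ close to $1$, let $g=(k^2-|y|^2)^{-1/2}$, cut off in $\frac{1+k}2<|y|<k$. Before the cutoff, $A_g=k^2g^3$ and $\nabla g-A_gy=(1-k^2)g^3y$. By \eqref{Mg}, \eqref{ext} and Cauchy--Schwarz,
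\[
\M_g'\le-c\|w_s\|^2_{L^2(B_4)}+C\sqrt{k-1}+o(1).
\]
Since $\M_g$ is bounded, averaging over a long interval proves the lemma.
\end{proof}

\subsection{Extraction of the linear term}

\begin{ppn}\label{quiet}
There are $\beta<1$ and, in the global case, a free wave $v$, with the following property. Every quiet sequence has a subsequence and a finite set $\cl V\subset\overline{B_\beta}$ such that, uniformly for $t/t_n$ in compact subsets of $(0,\infty)$,
\[
\|w\|_{L^2(B_4)}\to0,\qquad \|\psi(x/t)\vec u(t)-\vec v(t)\|_\HH\to0 .
\]
Here $\psi$ is any cutoff that vanishes near $\cl V$ and equals $1$ near $\{|y|\ge1\}$.
\end{ppn}

\begin{proof}
Let $u_n=t_n^mu(t_n\cdot,t_n\cdot)$. We pass to subsequences freely.

\emph{Step 1: the interior.} By \eqref{ext} and Lemma \ref{noss}, $u_n\to0$ in $C_{loc}L^2_{loc}$. By \eqref{M2} and \eqref{Mg} there is a measure $\mathfrak m(dy)$, independent of $t$, such that $\cl L[u_n]\,dx\,dt\rightharpoonup\mathfrak m\,dt$. By the last identity in \eqref{laws}, both $|\nabla u_n|^2-(\p_tu_n)^2$ and $|u_n|^{2^*}$ converge to $N\mathfrak m\,dt$.

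At $t=1$, the limit of $\rho[u_n]\,dx$ has finitely many atoms of mass at least $\eps_0$. Near any other point, $u_n$ is bounded in $S$ by (P2), so it tends to $0$ in $L^{2^*}_{t,x}$. Thus $\cl V=\supp\mathfrak m$ consists of some of these atoms. Quietness gives $\p_tu_n=-y\cdot\nabla u_n+o(1)$ in $L^2_{loc}$. Hence $\rho[u_n]\to0$ locally where $y\notin\cl V$ and $|y|\ne1$. By (P2) this holds locally uniformly in $t$.

\emph{Step 2: the light cone.} Test $\dv\mathbf P_0=0$ with $(t-r)\varphi$, where $\varphi$ is supported near the cone. Since $|t-r|\rho[u_n]\to0$ there, we obtain
\[
\iint\varphi\,\big(\cl L[u_n]+\p_tu_n(\p_t+\p_r)u_n\big)\to0 .
\]
Also $(\p_t+\p_r)u_n\to0$ in $L^2$ there. So $\cl V\subset B_1$, and $\nabla'u_n\to0$ in $L^2$ near the cone.

Fix $\psi$. For almost every $\tau>0$, put $\tau_n=\tau t_n$. Let $V_n$ be the free wave with data $\psi(x/\tau_n)\vec u(\tau_n)$ at time $\tau_n$, cut off in $2<|y|<3$. After rescaling $\tau_n$ to $1$, the quantity $\cl K$ of Lemma \ref{disp} tends to $0$. Therefore, for every $c>0$,
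\begin{equation}\label{out}
\|V_n\|_{S([\tau_n,\infty))}+\sup_{t\ge\tau_n}\|\p V_n(t)\|_{L^2(|r-t|>c\tau_n)}\to0 .
\end{equation}
Choose $c$ so that $\psi=1$ for $|y|>1-c$.

\emph{Step 3: blow--up solutions.} Here $\psi\vec u(\tau_n)=\vec v(0)+\vec V_n(\tau_n)+o(1)$. Fix a small $T$ and let $\eps=\|S(t)\vec v(0)\|_{S([0,T])}$. By (P1), (P2) and \eqref{out}, on $r>T-c\tau_n$ we have
\[
\vec u(T)=S(T)\vec v(0)+\vec V_n(T)+O(\eps^{c'})+o(1),
\]
with $c'>0$. The shell $|r-T|<c\tau_n$ carries almost all the energy of $V_n$, and almost none of the energy of the two fixed functions. Hence $\limsup\|\vec V_n\|_\HH\lesssim\eps^{c'}$. Letting $T\to0$ gives $\vec V_n\to0$.

\emph{Step 4: global solutions.} Here $\psi\vec u(\tau_n)=\vec V_n(\tau_n)+o(1)$. By (P1), (P2) and \eqref{out},
\begin{equation}\label{pers}
\sup_{t\ge\tau_n}\|\p(u-V_n)(t)\|_{L^2(r>t-c\tau_n)}\to0 .
\end{equation}
For $k\ge n$, evaluate $\langle\vec V_k-\vec V_n,\vec V_n\rangle_\HH$ at a time $t\ge\tau_k$. By \eqref{out} and \eqref{pers} it tends to $0$ as $n\to\infty$, uniformly in $k$. If $v$ is a weak limit of the $V_k$, it follows that $\|\vec V_n\|_\HH\to\|\vec v\|_\HH$. So $V_n\to v$ strongly. Then $\|\p(u-v)(t)\|_{L^2(r>t-A)}\to0$ as $t\to\infty$ for every $A$. By \eqref{rad}, this determines $v$ independently of the sequence.

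In both cases the asserted convergence follows. Near the cone it holds for $t\ge\tau_n$ by (P1) and (P2), elsewhere it holds by Step 1, and $\tau$ can be arbitrarily small.

\emph{Step 5.} Suppose that no uniform $\beta$ exists. Each point of $\cl V$ carries energy at least $\eps_0$, while $v$ carries none inside the cone in the limit. A diagonal choice then gives a quiet sequence along which $u-v$ has energy $\gtrsim\eps_0$ in $r>\beta_nt_n$, with $\beta_n\to1$. This contradicts what we have proved for that sequence.
\end{proof}

\subsection{Every sequence of times is quiet}

\begin{ppn}\label{allquiet}
$\cl D(s)\to0$ as $s\to s_*$.
\end{ppn}

\begin{proof}
Fix the data of Proposition \ref{mono} with $\overline{B_\beta}$ in the interior of $\cl C$. Write $o_\eta(1)$ for quantities that vanish when first $s\to s_*$ and then $\eta\to0$. By Proposition \ref{quiet}, (P1) and (P2), on any interval where $\cl D\le\eta$ the hypothesis \eqref{hyp} holds with $\eps=o_\eta(1)$.

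Suppose that the proposition fails. Fix $0<\eta<\limsup\cl D$ so small that this $\eps$ is less than $\eps_1$. For $\eta'\ll\eta$, call an \emph{excursion} a component $(a,b)$ of $\{\cl D>\eta'\}$ on which $\cl D$ reaches $\eta$. There are infinitely many, and their lengths are bounded by Lemma \ref{exist}.

Between consecutive excursions we have $\cl D<\eta$, with $\cl D=\eta'$ at both ends. There $\NN(w)=o_{\eta'}(1)$, by \eqref{ext} and Proposition \ref{quiet}. So $\M$ increases by at most $o_{\eta'}(1)$ between excursions. We show that, for small $\eta'$,
\begin{equation}\label{drop}
\M(b)\le\M(a)-c\eta
\end{equation}
on each excursion near $s_*$. This contradicts the boundedness of $\M$.

We have $|\cl D'|\le\cl D$ and $\cl D''=\cl D-2\|w_s\|^2_{L^2(B_4)}$. Hence $\int_a^b\|w_s\|_{L^2(B_4)}^2ds\ge\eta-2\eta'\ge\eta/2$. Rescale so that $a=0$, and fix a small $\eps$. Let $\M^\eps(t)$ be the functional \eqref{M1} with weight $g_0$, for self-similar variables with vertex $(-\eps,0)$, and with its integrand cut off in the layer $\eps/4<r-t<\eps/2$. Moving the vertex replaces $D$ by $D+\eps u_t$. On time intervals of bounded length the layer contributes $o(1)$, by \eqref{ext}. So for $t\in[e^b,e^{b+1}]$,
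\[
\M^\eps(t)\le\M^\eps(1)-c\eta+C\eps+o(1).
\]

It remains to compare $\M^\eps$ with $\M$. Over $K$, moving the vertex changes the integral by $O(\eps)$. At the times considered, the part over $K\setminus\cl C$ is $o_{\eta'}(1)$.

Consider the part outside $K$ at $t=1$. There $u$ may be replaced by $v$, at a cost $o_{\eta'}(1)$. In the blow--up case $v$ contributes $o(1)$. In the global case, Lemma \ref{disp} and density show that its energy concentrates on $r=t$, with $v$, $\nabla'v$ and $(\p_t+\p_r)v$ tending to $0$. So it contributes $O(\sqrt\eps)$. Hence $\M^\eps(1)\le\M(a)+C\sqrt\eps+o_{\eta'}(1)$.

At the other end, choose $t\in[e^b,e^{b+1}]$ at which $\|w\|_{L^{2(N+1)/(N-2)}(\cl O)}=o_{\eta'}(1)$. Outside $K$ only the term $F$ is negative. It is $o_{\eta'}(1)$ by \eqref{hardy}, applied after a cutoff between the layer and the shifted cone. By \eqref{Mchi}, $\M(\log t)=\M(b)+o_{\eta'}(1)$. Hence $\M^\eps(t)\ge\M(b)-C\eps-o_{\eta'}(1)$. Choosing $\eps$ and then $\eta'$ small proves \eqref{drop}.
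\end{proof}

\section{Exclusion of collisions}

Fix $|\ell|<1$ and $M$. Constants in this section may depend on them. Let $\xi=x-\ell t$ and $\cl T_R=\{|t|<R,\ |\xi|<R\}$. For a solution $u$ put $d\nu=(\rho+u^2/r^2)|_{t=0}\,dx$ and
\[
d(R)^2=\frac1R\iint_{\cl T_R}|\p_\ell u|^2,\qquad \alpha(R)^2=\int\min(1,r/R)^2\,d\nu .
\]
The function $\alpha$ is nonincreasing, while $R\alpha(R)$ and $Rd(R)^2$ are nondecreasing. An \emph{$\eta$-neck} is a sequence of solutions $u_n$ on $[-R_n,R_n]$, with $R_n\to\infty$ and $\|\vec u_n(t)\|_\HH\le M$, such that
\[
d_n+\alpha_n\le\eta\ \text{ on }[1,R_n],\qquad d_n(R_n)+\alpha_n(R_n)\to0 .
\]
Rescaling by any fixed $T\ge1$ gives another $\eta$-neck. We often drop the index $n$.

\begin{ppn}\label{neck}
If $\eta$ is small enough, every $\eta$-neck satisfies $d_n(1)\to0$ and $\lim_{R\to\infty}\limsup_n\alpha_n(R)=0$.
\end{ppn}

We shall bound $d$ by $\alpha$, and then show that $\alpha$ decays.

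\subsection{Estimates in a neck}

\begin{lem}\label{cyl}
$R^{-3}\iint_{\cl T_R}(|\xi|^2\rho+u^2)\lesssim d(2R)^2+\alpha(R)^2$.
\end{lem}

\begin{proof}
Let $R=1$ and denote the right side by $A$. Integrating along $\p_\ell$ gives $\iint_{\cl T_2}u^2\lesssim A$. Let $\varphi=\theta(t)\varphi_0(\xi)$ be supported in $\cl T_2$. Here $\varphi_0$ is $|\xi|$ times a cutoff, and $\theta$ is a cutoff that is nonincreasing in $|t|$. By \eqref{laws},
\[
\frac d{dt}\int\varphi_0^2e_\ell=-\int\nabla\varphi_0^2\cdot(\nabla u+\ell u_t)\,\p_\ell u .
\]
Hence $\iint\varphi^2e_\ell\le CA+C\iint\varphi|\p u||\p_\ell u|$. On the other hand,
\[
Ne_\ell+\tfrac m2\Box u^2=Nu_t\p_\ell u+|\nabla u|^2-u_t^2\ge c|\p u|^2-C|\p_\ell u|^2 .
\]
Together these give $\iint\varphi^2|\p u|^2\lesssim A$. The last identity in \eqref{laws} then bounds $\iint\varphi^2|u|^{2^*}$.
\end{proof}

By (P2), the $S$ norm and the energy norm at each time on $\cl T_R\cap\{|\xi|>\delta R\}$ are at most
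\begin{equation}\label{outer}
C_\delta\big(d(4R)+\alpha(R)\big),
\end{equation}
provided that this is small. Apply this with $R=R_n/4$, and apply (P2) from $t=0$ farther out. For every $\delta>0$ we get
\begin{equation}\label{top}
\sup_{|t|\le R_n/20}\int_{|\xi|>\delta R_n}\rho\,dx\to0 .
\end{equation}

\begin{lem}\label{twosided}
In an $\eta$-neck with $\eta$ small, $d_n(T)\le C\alpha_n(T)+o(1)$ for each $T\ge1$.
\end{lem}

\begin{proof}
Use self-similar variables with vertex $(-T,-\ell T)$, so that $y=\ell+\xi/(t+T)$. Let $\cl C$ be a small ball centered at $\ell$, and let $\sigma$ be much smaller than its radius. Let $I$ correspond to $0\le t\le t_2=cR_n$. Then \eqref{hyp} holds by \eqref{outer}.

The end of $\cl Z$ near $t_2$ contributes $o(1)$ to $\|w\|_{H^1(\cl Z)}$, by \eqref{top}. Each remaining block of $\cl Z$ is controlled through (P2) by the data on an annulus $r\simeq t+T$. Thus $\|w\|_{H^1(\cl Z)}\lesssim\alpha(T)+o(1)$.

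Denote the functional by $\M^+(t)$, and let $\M^-(t)$ be the same functional for the solution $u(-t,-x)$. Let $g=\chi g_0$ and $\gamma=g(\ell)$, and let $E_\ell=\int e_\ell\,dx$, which is conserved. In these variables
\[
D=(t+T)\p_\ell u+\xi\cdot\nabla u+mu .
\]
By \eqref{M2} and \eqref{top}, $\M^\pm(t_2)=\gamma E_\ell+o(1)$. At $t=0$,
\[
\M^\pm(0)=\int g(\ell\pm x/T)\Big[e_\ell\pm\frac1Tu_t(x\cdot\nabla u+mu)\Big]dx+O\Big(T^{-2}\int_{r<2T}u^2\Big).
\]
The terms of first order in $1/T$ cancel in the sum. Therefore
\begin{equation}\label{sum}
\sum_\pm\big(\M^\pm(t_2)-\M^\pm(0)\big)\ge2\gamma\int_{r>2T}e_\ell\,dx-CT^{-2}\int_{r<2T}r^2d\nu-o(1).
\end{equation}
The right side is at least $-C\alpha(T)^2-o(1)$. Proposition \ref{mono}(a) now gives $b_\pm^2\lesssim\alpha(T)^2+o(1)$ for the two bulk terms. The functions $D$ for the parameters $2T$ and $T$ differ by $T\p_\ell u$. Hence $d(\delta T)^2\lesssim\alpha(T)^2+o(1)$ for a fixed $\delta>0$. Replace $T$ by $T/\delta$ to conclude.
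\end{proof}

We next show that a neck emits almost no radiation. Let $\zeta$ be a cutoff with $\zeta=0$ on $B_1$ and $\zeta=1$ outside $B_2$. For $L\in\R$, let $u^L$ be the solution with data $\zeta(\xi)\vec u(L)$ at time $L$, and let $V^L=S(t)\vec u^L(0)$.

Suppose that $\eta$ is small in terms of $L$. By \eqref{outer}, Lemma \ref{twosided} and (P2), $u^L$ is a global solution of norm at most $C_L\alpha(1)+o(1)$. It equals $u$ for $|x-\ell L|>2+|t-L|$. For $L\ge0$ this set contains $\{t\ge L,\ r>t-A_L\}$, where $A_L=(1-|\ell|)L-2$. We use \eqref{top} at $t=R_n/20$, then (P1), and then the fact that the exterior energy of a free wave decreases. The same argument applies in the past. This gives
\begin{equation}\label{norad}
\|\cl R_\pm V^{\pm L}\|_{L^2(\pm z>-A_L)}\le C_L\alpha(1)^p+o(1).
\end{equation}

\subsection{Decay of the tail}
If $N=3$, let $\kappa_n(T)$ be the mean of $ru_n(0,x)$ over the sphere $r=2T$. If $N\ge4$, let $\kappa_n=0$.

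\begin{lem}\label{decay}
There are $\lambda>1$ and $C$ such that every $\eta$-neck with $\eta$ small satisfies
\[
\lambda\alpha_n(\lambda)^2\le\tfrac12\alpha_n(1)^2+C\kappa_n(1)^2+o(1).
\]
\end{lem}

\begin{proof}
Fix $L_0$ with $A_{L_0}=1$, and put $C_1=3+2L_0$ and $\lambda=4C_1^2$. Suppose that the lemma fails for this $\lambda$. Then there are $\eta_j$-necks with $\eta_j\to0$ that violate it with $C=j$, by a positive margin along a subsequence. From the $j$-th neck choose a member so far along that the errors $o(1)$ above are negligible compared with every power of $\alpha:=\alpha(1)$. A diagonal choice achieves this for countably many values of the parameters $\chi,T,L$.

We obtain a sequence of solutions with $\alpha\to0$, $\kappa(1)=o(\alpha)$ and $\lambda\alpha(\lambda)^2>\alpha^2/2$. Since $\lambda\alpha(\lambda)^2\le\alpha^2/4+\lambda\nu\{r>C_1\}$, it suffices to prove that
\begin{equation}\label{goal}
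\nu\{r>C_1\}=o(\alpha^2).
\end{equation}
We pass to subsequences freely.

\emph{Step 1: the weak limit vanishes.} By Lemmas \ref{cyl} and \ref{twosided}, $u/\alpha$ has a weak limit $\phi$ in $L^2_{loc}(\R^{1+N})$. By \eqref{outer}, $u/\alpha$ is locally bounded in energy off the line $\xi=0$, and $\Box\phi=0$ there. The equation also gives weak convergence there at each fixed time. For $|x-\ell L|>2+|t-L|$, $\phi$ equals the weak limit of $V^L/\alpha$. By \eqref{norad} with $L$ large,
\begin{equation}\label{phirad}
\lim_{t\to\pm\infty}\int_{r>|t|-A}|\p\phi|^2dx=0\qquad\text{for every }A .
\end{equation}

If $N\ge4$, there are cutoffs equal to $1$ near a point with arbitrarily small $H^2$ norm. Hence $\Box\phi=0$ everywhere. Any mollification of $\phi$ is then a finite energy free wave satisfying \eqref{phirad}. So $\phi=0$.

If $N=3$, the same argument shows that $\Box\phi$ annihilates the test functions that vanish on the line. So $\Box\phi=\mu(t)\delta_0(\xi)$ for a distribution $\mu$. For $g\in C_c^\infty(\R)$, let $U$ be the Lorentz transform, with velocity $\ell$, of $\frac1{2r}\int_{t-r}^{t+r}g$. It is a smooth finite energy free wave that vanishes for $r<|t|-C$. Its trace on the line is an arbitrary test function. Consider the bilinear form associated with the quadratic part of $E_\ell$, evaluated on $(\phi,U)$. It changes by $\langle\Box\phi,\p_\ell U\rangle$ between $t=-\infty$ and $t=+\infty$, and it vanishes at both ends by \eqref{phirad}. Hence $\mu$ is constant.

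Subtracting a multiple of the Lorentz transform of $1/r$ and arguing as before, we see that $\phi$ equals that multiple. The multiple is zero because $\kappa(1)=o(\alpha)$.

\emph{Step 2: separating the two time directions.} Let $V^\pm=V^{\pm L_0}/\alpha$ and $Z=V^+-V^-$. By Step 1 these free waves tend weakly to $0$. For $r>C_1-1$, the data of both $V^\pm$ equal $\vec u(0)/\alpha$. So the data of $Z$ are compactly supported. By \eqref{norad}, $\cl R_\pm V^\pm\to0$ on $\pm z>-1$.

Let $Y_\vartheta$ be given by Lemma \ref{psdo}. If $\vartheta$ is supported in $(-1,1)$, then
\[
\int\vartheta|\cl R_\pm Z|^2=\langle Y_\vartheta,V^+\rangle_\HH-\langle Y_\vartheta,V^-\rangle_\HH+o(1)\to0 .
\]
Here the first product is computed with $\cl R_+$ and the second with $\cl R_-$.

Now take $\vartheta=1$ for $z\le-\frac12$ and $\vartheta=0$ for $z\ge\frac12$. Put $V=V^+-Y_\vartheta=V^-+(Z-Y_\vartheta)$. Then
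\begin{equation}\label{V}
\cl R_\pm V\to0\ \text{ on }\pm z>-\tfrac12,\qquad \|\vec V(0)-\vec u(0)/\alpha\|_{\HH(r>C_1)}\to0 .
\end{equation}
By Hardy's inequality outside a ball, \eqref{goal} follows once we know that $\vec V\to0$. For odd $N$ this is immediate, because $\cl R_-=\pm\cl R_+$.

\emph{Step 3: even dimensions.} By \eqref{mellin}, $V$ is asymptotically invariant under each fixed dilation. So the first part of \eqref{V} extends to $\pm z>-A$ for every $A$. Hence \eqref{mellin} applies to dilations about any fixed point of space-time. In particular the energy of $\vec V(0)$ in any fixed annulus, with any center, tends to $0$. Indeed, arbitrarily many disjoint annuli carry asymptotically the same energy. By \eqref{V} and (P2),
\begin{equation}\label{escape}
\int_{r<2T}r^2d\nu\le(C_1^2+o(1))\alpha^2,\qquad \int_{r>2T}e_\ell\,dx\ge(c\|\vec V\|_\HH^2-o(1))\alpha^2
\end{equation}
for each fixed $T>C_1$.

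We repeat the proof of Lemma \ref{twosided}. This time we fix $K$, take $\chi$ with small $H^2$ norm, and take $T$ large in terms of $\chi$. Let $\mathsf A$ generate the dilations about $(-T,-\ell T)$, and let $\bar V=\mathbf 1_{|\mathsf A|\le1}V$. Then $V-\bar V\to0$ and $\mathsf A^k\bar V\to0$ in $\HH$ for each $k\ge1$. Let $\bar w$ be $\alpha\bar V$ in self-similar variables.

For any free wave $U$ and any dyadic frequency $\mu$, Bernstein's inequality gives
\[
t^{-1}\|P_\mu U(t)\|_{L^2(r<4t)}\lesssim\min\big((t\mu)^{-1},(t\mu)^m\big)\|P_\mu\vec U\|_\HH .
\]
By Schur's test, its self-similar form has norm $\lesssim\|\vec U\|_\HH$ in $L^2(\R\times B_4)$. We apply this to $\mathsf A^k\bar V$ and use elliptic regularity in $B_1$. We obtain
\[
\|\bar w\|_{L^2_sC^1(K)}\lesssim\alpha\|\vec V\|_\HH,\qquad \|\p_s^k\bar w\|_{L^2(\R\times B_4)}+\|\p_s^k\bar w\|_{L^2_sC^1(K)}=o(\alpha)\quad(k\ge1).
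\]
Consequently, on every unit interval in $s$, $(\bar w,\bar w_s)$ is $o(\alpha)$ in $L^2(B_4)$ and in $C^1(K)$.

On the end of $\cl Z$ near $t_2$ we have $w=o(\alpha)$ in $H^1$. The rest of $\cl Z$ is determined by the data in $r>C_1$. There $w-\bar w=o(\alpha)$ in $H^1$, by \eqref{V}, (P1) and (P2). So Proposition \ref{mono}(b) applies in both time directions, with its parameter $\kappa$ tending to $0$. Moreover
\[
\|(\cl B-\cl B^*)\bar w\|_{L^2}\le C\|\chi\|_{H^2}\,\alpha\|\vec V\|_\HH+o(\alpha),
\]
where $C$ does not depend on $\chi$. Combining this with \eqref{sum} and \eqref{escape} gives
\[
c\|\vec V\|_\HH^2\le C\|\chi\|_{H^2}^2\|\vec V\|_\HH^2+C_\chi T^{-2}+o(1).
\]
Choose $\chi$ so that the first term on the right is absorbed, and then let $T\to\infty$. We get $\vec V\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neck}]
Let $T_j=\lambda^j$. It suffices to argue along a subsequence for which the limits $a_j=\lim_nT_j^{1/2}\alpha_n(T_j)$ and $k_j=\lim_n\kappa_n(T_j)$ exist. Lemma \ref{decay}, rescaled, gives $a_{j+1}\le\frac34a_j+C|k_j|$.

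If $N\ge4$, then $a_j\to0$. By Lemma \ref{twosided}, $d_n(1)^2\le T_jd_n(T_j)^2\lesssim a_j^2+o(1)$. This proves the proposition in that case.

Let $N=3$. We apply \eqref{norad} with $L=0$ at scale $T_j$, together with d'Alembert's formula for the spherical mean. This gives
\[
|k_{j+1}-k_j|\lesssim\alpha_j^4a_j,\qquad \alpha_j:=T_j^{-1/2}a_j\le\eta .
\]
So $\max(a_j,4C|k_j|)$ grows by a factor of at most $1+C'\alpha_j^4$ at each step. For small $\eta$ this first shows that $\alpha_j$ decays geometrically, and then that $a_j$ is bounded. Hence
\[
\limsup_n\big(d_n(T)+\alpha_n(T)\big)\lesssim T^{-1/2}\qquad(T\ge1).
\]
Along a subsequence, $|\p_\ell u_n|^2dx\,dt$ therefore converges vaguely to a finite measure $\mu$. We must show that $\mu=0$.

Let $\tau=t-\ell\cdot x$ and $\mathbf I=\tau\mathbf P_\ell-(1-|\ell|^2)\mathbf J$. By \eqref{laws},
\[
\dv\mathbf I=(\p_\ell u)^2,\qquad \p\tau\cdot\mathbf I=\tau(\p_\ell u)^2-(1-|\ell|^2)D\,\p_\ell u ,
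\]
where $D=t\p_\ell u+\xi\cdot\nabla u+mu$. Test with $\varphi(\tau/T)\chi(\xi/(\Lambda T))$, where $\varphi$ and $\chi$ are compactly supported cutoffs equal to $1$ near $0$. Let $n\to\infty$.

By Lemma \ref{cyl}, $\xi\cdot\nabla u+mu$ has $L^2$ norm $O(\Lambda T)$ on the support of the test function. So the term containing $\varphi'$ is at most $C_\Lambda\,\mu\{|\tau|\gtrsim T\}^{1/2}$. It tends to $0$ as $T\to\infty$.

The term containing $\nabla\chi$ is bounded by the integral of $\rho+u^2/|\xi|^2$ over $\{|\tau|\lesssim T,\ |\xi|\simeq\Lambda T\}$. There $u$ agrees locally with global solutions of norm $O((\Lambda T)^{-1/2})$, by \eqref{outer}. Their energy on each spacelike hyperplane $\tau=\mathrm{const}$ is $O((\Lambda T)^{-1})$. So this term is $O(1/\Lambda)$. Letting $T\to\infty$ and then $\Lambda\to\infty$ gives $\mu=0$.
\end{proof}

\section{Expansion as a sum of rescaled solitons}

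We now prove Theorems \ref{thm1} and \ref{thm2}, in the setting of Section 5. Let $t_n=e^{s_n}$ with $s_n\to s_*$ be arbitrary. It is quiet by Proposition \ref{allquiet}. By Proposition \ref{quiet}, after extraction,
\[
\vec u(t_n)-\vec v(t_n)=\sum_{\ell\in\cl V}\chi_\ell(x/t_n)\vec u(t_n)+o_\HH(1),
\]
where $\chi_\ell$ is a cutoff to a small neighborhood of $\ell$.

Fix $\ell\in\cl V$. Rescale $t_n$ to $1$, move the point $(1,\ell)$ to the origin, and truncate by (P3). We obtain bounded solutions $u_n$ on a fixed interval $[-R_0,R_0]$. Their energy at $t=0$ concentrates at the origin. We also have $d_n(R_0)\to0$, because $t\p_\ell u=D-(x-\ell t)\cdot\nabla u-mu$ and the energy concentrates on the line $x=\ell t$.

It remains to show that $\vec u_n(0)$ has a multi-soliton subsequence with all velocities equal to $\ell$, and with scales and centers tending to $0$. A \emph{frame} is a sequence of centers $x_n\to0$ and scales $\lambda_n\to0$. To work in a frame means to translate by $x_n$ and rescale by $\lambda_n$.

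\subsection{Expansion up to a dispersive error}

\begin{lem}\label{frames}
In every frame, $\p_\ell u_n\to0$ in $L^2_{loc}(\R^{1+N})$.
\end{lem}

\begin{proof}
Center $d_n$ and $\nu_n$ at $x_n$, and suppose that $d_n(\lambda_n)\ge c>0$ along a subsequence. For $j>1/c$, let $r_{n,j}$ be the largest $R\le R_0/2$ with $d_n(R)\ge1/j$. For large $n$ we have $d_n(r_{n,j})=1/j$. Hence $r_{n,j}/r_{n,j'}\le(j/j')^2$ for $j'>j$.

After extraction, the limits $m_j=\lim_n\nu_n(B_{r_{n,j}})$ exist, and they increase to a finite limit $m_\infty$. Fix $j_0$ with $1/j_0$ and $m_\infty-m_{j_0}$ small. Let $j_n\to\infty$ slowly, and put $R_n=r_{n,j_n}$. Then $\nu_n\{\delta R_n<r<R_n\}\to0$ for every $\delta>0$.

Truncate at scale $R_n$ by (P3), and rescale by $\Lambda r_{n,j_0}$ with $\Lambda$ large. The result is an $\eta$-neck with $\eta$ as small as we wish, and with $d_n(1)\ge\Lambda^{-1/2}/j_0$. This contradicts Proposition \ref{neck}. The same argument applies with $\lambda_n$ replaced by any fixed multiple of it.
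\end{proof}

Since $\p_t\p_\ell u_n$ is bounded in $L^\infty\dot H^{-1}$, the lemma also gives $\p_\ell u_n(0)\rightharpoonup0$ in every frame. Every weak limit of $u_n$ in a frame is therefore of the form $Q(x-\ell t)$, with $Q\in\Sigma_\ell\cup\{0\}$.

Apply G\'erard's profile decomposition for the embedding $\dot H^1\subset L^{2^*}$ \cite{Ger} to $u_n(0)$. Its profiles are weak limits in pairwise orthogonal frames, so they lie in $\Sigma_\ell$. Sobolev's inequality bounds the $\dot H^1$ norm from below on $\Sigma_\ell$, so there are finitely many. Hence
\[
\vec u_n(0)=\sum_{j=1}^J(Q_{j,n},-\ell\cdot\nabla Q_{j,n})+\vec g_n ,
\]
where the first component of $\vec g_n$ tends to $0$ in $L^{2^*}$, and $\vec g_n\rightharpoonup0$ in every frame. Write $\p g_n=(g_{1,n},\nabla g_{0,n})$. Passing to the frame of each profile shows that, for any balls or annuli $E_n$,
\begin{equation}\label{orth}
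\int_{E_n}|\p g_n|^2=\int_{E_n}\p g_n\cdot\p u_n(0)+o(1).
\end{equation}

\subsection{Expansion in the energy space}
We show that $\vec g_n\to0$. Work in a frame, or in the original coordinates, and along a subsequence. Let $\varrho$ and $\mu$ be the vague limits of $\rho[u_n](0)\,dx$ and $|\p g_n|^2dx$.

We first check that $\mu$ vanishes near every point $a$ with $\varrho\{a\}<\eps_0$. Near $(0,a)$, $u_n$ is bounded in $S$ by (P2), so it converges strongly in $L^{2^*}_{t,x}$. By the last identity in \eqref{laws}, the local integrals of $|\nabla u_n|^2-(\p_tu_n)^2$ converge to those of the weak limit. Since $\p_\ell u_n\to0$, the convergence is strong in $H^1_{loc}$, and hence in energy at almost every time. By (P1) and (P2) it is strong near $a$ at $t=0$. Now \eqref{orth} gives $\mu=0$ near $a$.

Call a choice of subsequence, frame and point $a$ \emph{bad} if $\mu\{a\}>0$. Then $\varrho\{a\}\ge\eps_0$. Suppose that $\vec g_n\not\to0$, so that the origin is bad in the original coordinates. Fix a small $\eps\in(0,\eps_0)$. Take a bad choice for which $\varrho\{a\}$ is within $\eps/2$ of its infimum over all bad choices, and work in its frame.

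Let $R_n\to0$ so slowly that, for every fixed $\delta>0$, the two measures of $B(a,\delta R_n)$ converge to $\varrho\{a\}$ and $\mu\{a\}$. Let $B(x_n,\lambda_n)$ be a smallest ball carrying mass $\varrho\{a\}-\eps$ of $\rho[u_n](0)\,dx$ restricted to $B(a,R_n)$. Then $\lambda_n+|x_n-a|=o(R_n)$.

Truncate at scale $R_n$ about $x_n$, and rescale by $\Lambda\lambda_n$ with $\Lambda$ large. By Hardy's inequality outside a ball and Lemma \ref{frames}, the result is an $\eta$-neck, with $\eta$ small if $\eps$ is small. Proposition \ref{neck} and \eqref{orth} give
\[
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\int_{\Lambda\lambda_n<|x-x_n|<R_n/2}|\p g_n|^2=0 .
\]
So in the frame $(x_n,\lambda_n)$ the new limit $\mu'$ has mass at least $\mu\{a\}>0$. It is supported on finitely many points, and one of them, $a'$, is bad. By the minimality of $\lambda_n$, we have $\varrho'\{a'\}\le\varrho\{a\}-\eps$. This contradicts our choice. Hence $\vec g_n\to0$.

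Summing over $\ell\in\cl V$ and undoing the scaling proves Theorem \ref{thm2}. In the blow--up case we also sum over $\cl S$ and restore the direction of time. If $J=0$, then $\vec u(t_n)\to\vec v_0$ in $\HH$, and $u$ would extend beyond $T_+$. So $J\ge1$, which proves Theorem \ref{thm1}. \qed

\end{document}
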